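\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\p}{\mathfrak p}
\newcommand{\e}{\mathrm e}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\C}{\mathbb C}
\newcommand{\ba}{\mathbf a}
\newcommand{\bi}{\mathbf i}
\newcommand{\w}{\mathbf w}

\title[Logarithmic forms and $S$-unit equations]{Bounds for $p$-adic logarithmic forms and for the solutions of $S$-unit equations, without the factor $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We remove the dependence on the prime from Yu's estimate for $p$-adic logarithmic forms. The new bound is still linear in the heights and in the logarithm of the exponents. It gives $\operatorname{ord}_p(2^{p-1}-1)\ll\log p$, and the height bound $c^sR_S(\log^\ast R_S)H$ for the solutions of $S$-unit equations.
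\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field, $S$ a finite set of places containing the infinite ones, and $\alpha,\beta\in K^\ast$. The classical explicit bounds for the solutions of
\begin{equation}\label{eq:1a}
\alpha x+\beta y=1\quad\text{in } x,y\in\mathcal O_S^\ast \tag{1.a}
\end{equation}
are nearly linear in the largest norm $P_S$ of the prime ideals in $S$; see Bugeaud and Gy\H ory \cite{BG} and Gy\H ory and Yu \cite{GY}. Le Fourn \cite{LF} and Gy\H ory \cite{G} replaced $P_S$ by the third largest norm.

The source of this factor is the theory of $p$-adic logarithmic forms. For $\xi$ in a finitely generated group, Yu's bound \cite{Y} for
\begin{equation}\label{eq:1b}
\ord_\p(1-\beta\xi) \tag{1.b}
\end{equation}
is nearly linear in $N(\p)$. It is therefore trivial when the exponents are small compared with $N(\p)$. For $\ord_p(2^{p-1}-1)$ the best published bound, due to Stewart \cite{St}, is $p^{1-o(1)}$.

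Our main result, Theorem~\ref{thm:1}, is a bound for \eqref{eq:1b} of the same shape as Yu's in which $\p$ does not occur. We apply it to Fermat quotients and to the prime factors of $a^n-b^n$ in Section~\ref{sec:2}, and to equation \eqref{eq:1a} and the $abc$ problem in Section~\ref{sec:3}.

There has been rapid progress on the $abc$ problem. For coprime $a+b=c$ with radical $R$, Zhang \cite{Z} proposed a proof of $\log c\ll_\epsilon R^\epsilon$, and Pasten \cite{P3} obtained $\log c\le R^{O(1/\log\log R)}$. Still more recently, an effective proof of the $abc$ conjecture by OpenAI, formalized in Lean and with very large constants, has been quoted in \cite{X1} and \cite{X2}. We know it only through these quotations, and we do not use it.

Granting that theorem and its analogue for number fields, Corollary~\ref{cor:2}(ii) and the results of Section~\ref{sec:3} are superseded asymptotically. Theorem~\ref{thm:1} and Corollary~\ref{cor:2}(i) are not. The $abc$ inequality gives $\ord_p(2^n-1)=o(n)$ uniformly in $p$, whereas we obtain $O(\log n)$.

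\section{Bounds for $p$-adic logarithmic forms}\label{sec:2}

Let $d$ and $D_K$ be the degree and the discriminant of $K$, let $h$ denote the absolute logarithmic height, and put $\log^\ast a=\max(1,\log a)$. For a place $v$, let $|\cdot|_v$ extend the corresponding standard absolute value of $\mathbb Q$. Put $N(v)=2$ if $v$ is infinite, and $N(v)=N(\p)$ if $v=\p$.

Let $\Gamma$ be a subgroup of $K^\ast$ generated, modulo torsion, by $\xi_1,\dots,\xi_m$. Let $\beta\in K^\ast$, and put
\[
\theta=\prod_{i=1}^m\max(1,h(\xi_i)).
\]
Let $H$ be any real number with $H\ge\max(1,h(\beta))$. The estimates of Matveev and Yu lead to the following.

\begin{thmx}[Evertse and Gy\H ory {\cite[Theorem 4.2.1]{EG}}]\label{thm:A}
Let $\Gamma$ have positive rank. For every place $v$ and every $\xi\in\Gamma$ with $\beta\xi\neq1$,
\[
-\log|1-\beta\xi|_v<c_1^m\,\frac{N(v)}{\log N(v)}\,\theta H\log^\ast\Bigl(\frac{N(v)h(\xi)}H\Bigr),
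\]
where $c_1$ is effectively computable in terms of $d$.
\end{thmx}

We prove the following.

\begin{thm}\label{thm:1}
For every prime ideal $\p$ of $K$ and every $\xi\in\Gamma$ with $\beta\xi\ne1$,
\begin{equation}\label{eq:main}
\ord_\p(1-\beta\xi)<c_2\,\theta H\log^\ast\Bigl(\frac{h(\beta\xi)}{\theta H}\Bigr),
\end{equation}
where $c_2=\e^{3d(m+15)}|D_K|^{1/2}\log^\ast|D_K|$.
\end{thm}

In particular, if $|b_i|\le B$ and $\xi_1^{b_1}\cdots\xi_m^{b_m}\neq1$, then
\[
\ord_\p(\xi_1^{b_1}\cdots\xi_m^{b_m}-1)<c_2\,\theta\log^\ast(mB).
\]
Compared with Theorem~\ref{thm:A}, the factor $N(\p)/(\log N(\p))^2$ has disappeared, and so has $N(\p)$ under the logarithm. The price is the factor depending on $D_K$ and a larger numerical constant. The first power of $\log B$ cannot be lowered, since $\ord_2(3^{2^j}-1)>j$.

Write $P(n)$ for the greatest prime factor of $n$.

\begin{cor}\label{cor:2}
Let $a>b\ge1$ be coprime integers and let $n\ge2$.
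\begin{enumerate}
\item[(i)] For every prime $p$ we have $\ord_p(a^n-b^n)<\e^{49}\log a\,\log^\ast n$. In particular
\[
\ord_p(a^{p-1}-b^{p-1})\ll\log a\,\log p.
\]
\item[(ii)] $\log\rad(a^n-b^n)\ge \e^{-49}(n-1)/\log^\ast n$.
\item[(iii)] $P(a^n-b^n)\gg\varphi(n)^2/\log n$.
\end{enumerate}
The implied constants are absolute and effective.
\end{cor}

Stewart's bound \cite{St} for the order in (i) is $p\exp(-\log p/(52\log\log p))\log a$ for large $p$. Jaswal \cite{J} proved that this order is $O(\sqrt p\log a)$ on average over $p$.

For (iii), Stewart \cite{St} obtained $n^{1+o(1)}$ for all large $n$, and Jaswal obtained $n^{3/2-\epsilon}$ for almost all $n$. Murty and Wong \cite{MW} deduced $n^{2-\epsilon}$ from the $abc$ conjecture. Our bound is within a factor $\log n$ of the bound $\varphi(n)^2$ conjectured by Stewart; see \cite[\S1]{J}.

The proof of Theorem~\ref{thm:1} starts by approximating fractional powers of $\beta\xi$ by elements of $\Gamma$, as in Bombieri \cite{B}. These elements are made congruent modulo $\p$ by multiplying them by integers of norm slightly less than $N(\p)$. Such correction factors appear in Pasten \cite[\S5.2]{P3}, which builds on Zhang \cite{Z}.

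The main new point is Proposition~\ref{prop:1}. It shows that a \emph{constant} saving in the size of the correction factors is enough, whatever $\p$ is. Its proof uses an interpolation determinant in the sense of Laurent (cf.\ \cite{BL}). The extra variable that yields the first power of $\log B$ goes back to Baker and Fel'dman. The zero estimate comes from the semistability of symmetric powers. For related uses of semistability see Faltings and W\"ustholz \cite{FW} and Maculan \cite{Ma}. The final inequality is modelled on the arithmetic Bogomolov inequality \cite{Mo}.

\section{Bounds for the solutions of $S$-unit equations}\label{sec:3}

Let $s=|S|$, let $R_S$ be the $S$-regulator, and let $\p_1,\dots,\p_t$ be the prime ideals in $S$. Denote by $P'_S$ the third largest of their norms, with $P'_S=1$ if $t\le2$. In this section $H=\max(1,h(\alpha),h(\beta))$. From now on $c_3,c_4,\dots$ are effectively computable and depend only on $K$.

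\begin{thmx}[Gy\H ory {\cite[Theorem 1]{G}}]\label{thm:B}
If $t>0$, every solution of \eqref{eq:1a} satisfies
\[
\max(h(x),h(y))<c_3^s\,\frac{P'_S}{\log^\ast P'_S}\Bigl(1+\frac{\log^\ast\log P_S}{\log^\ast P'_S}\Bigr)R_SH .
\]
\end{thmx}

Theorem~\ref{thm:1} removes the norms from this bound.

\begin{thm}\label{thm:3}
Every solution of \eqref{eq:1a} satisfies
\[
\max(h(x),h(y))<c_4^s\,R_S(\log^\ast R_S)H .
\]
\end{thm}

This is the shape known for ordinary units \cite{GY}. Since $R_S$ is comparable with $\prod_i\log N(\p_i)$, the bound is polynomial in $\log P_S$ for fixed $s$, whereas that of Theorem~\ref{thm:B} is nearly linear in $P'_S$.

\begin{cor}\label{cor:4}
If $a+b=c$ are coprime positive integers and $R=\rad(abc)\ge3$, then
\[
\log c\le\exp\bigl(C\sqrt{\log R\,\log\log R}\bigr)
\]
with an absolute constant $C$.
\end{cor}

This improves the bounds of \cite{Z} and \cite{P3}. Pasten \cite{P2} had obtained it when $a\le c^{1-\eta}$ for a fixed $\eta>0$.

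\section{Auxiliary results}\label{sec:4}

Put $n_v=[K_v:\mathbb Q_v]/d$. Then $h(x)=\sum_vn_v\log^+|x|_v$, and $\sum_v n_v\log|x|_v=0$ for $x\ne0$.

\begin{prop}\label{prop:1}
Let $y\in K^\ast$ have height $h>0$, and suppose that $|1-y|_\p\le\rho^e$, where $0<\rho<1$ and $e$ is a positive integer. Let $k\ge2$, and let $\chi_1,\dots,\chi_k\in[0,1/2]$ be rational numbers with $\chi_{\nu+1}-\chi_\nu\ge1/h$. Let $u_1,\dots,u_k\in K^\ast$, and let $U_v$ be positive numbers, almost all equal to $1$. Suppose that
\begin{gather}
|u_\nu|_v\,|y|_v^{\chi_\nu}\le U_v,\qquad |u_\nu-u_1|_\p\le\rho U_\p\qquad\text{for all $v$ and $\nu$},\label{eq:h1}\\
n_\p\log\rho+\sum_vn_v\log U_v\le-30.\label{eq:h2}
\end{gather}
Then $e<18(h/k)\log k$.
\end{prop}

The rest of this section is devoted to the proof. The spacing of the $\chi_\nu$ gives $k\le h$. Put $J=\max(2,\lceil\log k\rceil)$, so that $J\le3\log k$, and suppose for a contradiction that $e\ge6Jh/k$. Put
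\[
L=2J,\quad \kappa=kJ,\quad \lambda_l=\frac{L-l}{e}\ \ (0\le l<L),\quad \Lambda=\sum_l\lambda_l=\frac{J(2J+1)}e .
\]
Then
\begin{equation}\label{eq:par}
\lambda_0\le\min\Bigl(\frac13,\frac\Lambda J\Bigr),\quad \Lambda\le\frac J2,\quad\frac\Lambda\kappa\le\frac1{2h}\le\frac12,\quad\log(\kappa+1)\le2J .
\end{equation}
With $\bar\tau=(J-1)/2$ we also have
\begin{equation}\label{eq:mean}
\sum_l\lambda_l\,l=\frac{\Lambda(L-1)}3,\qquad \sum_l\lambda_l(l-\bar\tau)=\frac{\Lambda(J+1)}6 .
\end{equation}

We use $\kappa$ variables $T_\sigma$, where $\sigma=(\nu,\tau)$ with $1\le\nu\le k$ and $0\le\tau<J$, and we put $\chi_\sigma=\chi_\nu$. Consider the points
\[
\w_l=\Bigl(\tbinom l\tau u_\nu^{\,l-\tau}\Bigr)_{(\nu,\tau)}\in K^\kappa\qquad(0\le l<L).
\]
The coordinates $(1,0)$ and $(1,1)$ show that no two of them are proportional.

Call a basis $X_1,\dots,X_\kappa$ of the linear forms in $T$ \emph{adapted to $\w_l$} if $X_2,\dots,X_\kappa$ vanish at $\w_l$. Write $\det X$ for its determinant with respect to $T$. For each $l$ fix an adapted basis $X^{(l)}$ over $K$ with $X_1^{(l)}(\w_l)=\det X^{(l)}=1$.

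Let $D$ tend to infinity through integers for which $M=\Lambda D/\kappa$ is an integer. The symbols $O$ and $o$ refer to this limit, with all other data fixed. The letters $\ba,\bi$ denote vectors of $\kappa$ non-negative integers with sum $D$. Let $N_0$ be the number of such vectors, and put
\[
N_1=\frac{DN_0}{\kappa},\qquad N_2=\frac{D^2N_0}{\kappa(\kappa+1)}.
\]
Then
\begin{equation}\label{eq:mom}
\sum_\ba a_1=N_1,\quad\sum_\ba a_1^2=2N_2+O(DN_0),\quad\sum_\ba a_1a_2=N_2+O(DN_0).
\end{equation}

Let $z_0,\dots,z_{L-1}$ be variables, and define a matrix $\mathcal M(z_0,\dots,z_{L-1})$ as follows.
\begin{itemize}
\item The columns are the monomials $T^\bi z^j$ with $\chi\cdot\bi\le j<\chi\cdot\bi+M$. There are $N=MN_0=\Lambda N_1$ of them, and $0\le j\le D$.
\item The rows are the triples $(l,\ba,b)$ with $0\le b<\lambda_la_1$.
\item The entry is the coefficient of $(X^{(l)})^\ba(z-z_l)^b$ in $T^\bi z^j$.
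\end{itemize}
There are $\lambda_lN_1+O(N_0)$ rows with a given $l$, hence $N+O(N_0)$ rows in all. By \eqref{eq:mom}, sums over the rows with a given $l$ satisfy, up to $O(DN_0)$,
\begin{equation}\label{eq:rows}
\sum a_1=2\lambda_lN_2,\qquad\sum a_2=\lambda_lN_2,\qquad\sum b=\lambda_l^2N_2 .
\end{equation}

\begin{lemma}\label{lem:2}
The matrix $\mathcal M(1,y,\dots,y^{L-1})$ has rank $N$.
\end{lemma}

\begin{proof}
Embed $K$ in $\C$. The points $y^l$ are distinct because $h>0$. At each $x\in\mathbb P^1(\C)$ we choose a weighted basis of the linear forms:
\begin{itemize}
\item at $0$, the $T_\sigma$ with weights $-\chi_\sigma$;
\item at $\infty$, the $T_\sigma$ with weights $\chi_\sigma$;
\item at $y^l$, the basis $X^{(l)}$ with weights $-\lambda_l,0,\dots,0$;
\item elsewhere, the $T_\sigma$ with weights $0$.
\end{itemize}
Weights add under products and exterior products. Let $\mathcal V=\bigoplus_\sigma\C(z)T_\sigma$, and let $f\ne0$ lie in a symmetric or exterior power of $\mathcal V$. Expand $f$ in the basis at $x$. Let $\val_xf$ be the least value, over its terms, of the weight plus the order at $x$ of the coefficient. Put $\deg f=\sum_x\val_xf$. A generator of $\bigwedge^\kappa\mathcal V$ has degree $-\Lambda$.

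\emph{Step 1.} We show that the Pl\"ucker vector $p$ of any $q$-dimensional subspace $\mathcal U\subset\mathcal V$ satisfies
\begin{equation}\label{eq:ss}
\deg p\le-q\Lambda/\kappa .
\end{equation}
By Grothendieck's splitting theorem, $\mathcal U$ has a basis of polynomial vectors whose values at each finite point are independent and whose leading coefficients are independent. Let $p$ be their exterior product and $g$ the sum of their degrees. Let $U$ be the complex span of the constant vectors of the basis, and let $q_0=\dim U$. Then $g\ge q-q_0$.

Suppose that all forms in $U$ vanish at exactly $r$ of the points $\w_l$, and put $r'=\max(J-r,0)$. We have $\val_{y^l}p\le0$ for these $r$ indices, and $\val_{y^l}p\le-\lambda_l$ for the others. Since $\lambda_l\le\Lambda/J$,
\begin{equation}\label{eq:ss1}
\sum_l\val_{y^l}p\le-\Lambda r'/J=-kr'\Lambda/\kappa .
\end{equation}

Let $V_\nu$ be the span of $T_{\nu,0},\dots,T_{\nu,J-1}$. A non-zero form in $V_\nu$ takes at $\w_l$ the value $u_\nu^l\,\phi(l)$, where $\phi$ is a non-zero polynomial of degree less than $J$. Hence $\dim(U\cap V_\nu)\le r'$. Put
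\[
U_{\le\nu}=U\cap\bigoplus_{\mu\le\nu}V_\mu,\qquad U_{>\nu}=U\cap\bigoplus_{\mu>\nu}V_\mu,
\]
and $m_\nu=q_0-\dim U_{\le\nu}-\dim U_{>\nu}$. Thus $m_\nu\ge0$ and $m_0=0$. Since $U_{\le\nu}\cap U_{>\nu-1}=U\cap V_\nu$, we get
\[
m_{\nu-1}\ge\dim U_{\le\nu}-\dim U_{\le\nu-1}-r'.
\]
Summing over $\nu$ gives $\sum_{\nu=1}^{k-1}m_\nu\ge q_0-kr'$.

The two echelon forms of $U$ give index sets $I,I'$ of non-zero Pl\"ucker coordinates of $U$ with the following property. For each $\nu$, the numbers of their elements lying in the blocks after the $\nu$-th are $q_0-\dim U_{\le\nu}$ and $\dim U_{>\nu}$, respectively. Write $\chi_I=\sum_{\sigma\in I}\chi_\sigma$. Since $\chi_{\nu+1}-\chi_\nu\ge\Lambda/\kappa$,
\[
\chi_I-\chi_{I'}=\sum_\nu(\chi_{\nu+1}-\chi_\nu)m_\nu\ge(q_0-kr')\Lambda/\kappa .
\]
The fibres of $\mathcal U$ at $0$ and $\infty$ contain $U$. So $I$ extends to a coordinate of $p$ that is non-zero at $0$, and $I'$ extends to a coordinate of degree $g$. As $0\le\chi_\sigma\le1/2$,
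\[
\val_0p+\val_\infty p\le-\chi_I+\chi_{I'}+\frac{q-q_0}2-g\le-(q_0-kr')\frac\Lambda\kappa-\frac{q-q_0}2 .
\]
At all remaining points $\val_xp=0$. Adding \eqref{eq:ss1} and using $\Lambda/\kappa\le1/2$, we obtain \eqref{eq:ss}.

\emph{Step 2.} Take a Galois cover $\pi:\mathcal C\to\mathbb P^1$ whose ramification indices above $0$, $\infty$ and the $y^l$ are multiples of a common denominator of the weights. Extend the functions $\val_x$ to the points of $\mathcal C$. The vectors with non-negative valuations form a vector bundle $\mathcal E$ on $\mathcal C$, of rank $\kappa$ and degree $-\Lambda\deg\pi$. The subbundle defined by a subspace of $\mathcal V$ has degree $\deg\pi\cdot\deg p$.

The maximal destabilizing subbundle of $\mathcal E$ is Galois invariant, so it comes from a subspace of $\mathcal V$. By \eqref{eq:ss}, $\mathcal E$ is therefore semistable. Symmetric powers of a semistable bundle on a smooth complex projective curve are semistable \cite[Corollary 6.4.14]{La}. Hence every non-zero $F\in\operatorname{Sym}^D\mathcal V$ has $\deg F\le-D\Lambda/\kappa=-M$.

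A linear relation between the columns would give an $F\ne0$ with $\val_\infty F>-M$ and $\val_xF\ge0$ for all finite $x$. This is impossible.
\end{proof}

Fix an $N\times N$ minor $\Delta\in K[z_0,\dots,z_{L-1}]$ of $\mathcal M$ with $\Delta(1,y,\dots,y^{L-1})\ne0$.

We estimate $\Delta$ for $z_l$ in a valued field $\Omega\supset K$. Either $\Omega=\C$, and we put $\varepsilon=1$, or $\Omega$ is non-archimedean, and we put $\varepsilon=0$. In the second case we enlarge $\Omega$ so that all positive reals are absolute values.

For a basis $Y$ of the linear forms over $\Omega$, let $\|\w\|_Y$ be the Euclidean norm of $(Y_\sigma(\w))_\sigma$ if $\varepsilon=1$, and its maximum norm if $\varepsilon=0$. A basis $X$ is \emph{orthonormal for $Y$} if the transition matrix is unitary, respectively invertible over the valuation ring. For each $l$ there is such a basis adapted to $\w_l$, and it satisfies
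\[
|X_1(\w_l)\det X|=\|\w_l\|_Y\,|\det Y|.
\]

Let $\widetilde T_\sigma=t_\sigma T_\sigma$, where $t_\sigma\in\Omega^\ast$ and $\prod|t_\sigma|=1$. All coordinates of $\bi$ have the same sum over the columns. So we may replace $T^\bi$ by $\widetilde T^\bi$ in the columns without changing the absolute value of any $N\times N$ minor.

\begin{lemma}\label{lem:3}
For each $l$ let $X(l)$ be a basis over $\Omega$ adapted to $\w_l$. Let $\mathcal M'$ be the matrix formed with these bases, and $\|\mathcal M'\|$ the largest absolute value of its $N\times N$ minors. Then
\[
\log|\Delta|\le N_2\sum_l\lambda_l\log|X(l)_1(\w_l)\det X(l)|+\log\|\mathcal M'\|+o(N_2).
\]
\end{lemma}

\begin{proof}
The space of forms of degree $D$ whose degree in $X_1$ is at most $b/\lambda_l$ does not depend on the adapted basis. Hence $\mathcal M=G\mathcal M'$, where $G$ is block diagonal with respect to $(l,b)$ and triangular with respect to $a_1$.

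Write $X=X(l)$. The passage between $X$ and $X^{(l)}$ has determinant $\det X/X_1(\w_l)$ on the forms vanishing at $\w_l$, and is multiplication by $X_1(\w_l)$ on the quotient. So the part of $G$ belonging to $l$ has determinant
\[
X_1(\w_l)^{\sum a_1}\bigl(\det X/X_1(\w_l)\bigr)^{\sum a_2}.
\]
By \eqref{eq:rows}, $\log|\det G|$ is the first term of the asserted bound, up to $O(DN_0)$.

By Jacobi's identity, each $N\times N$ minor of $G$ is $\pm\det G$ times a minor of $G^{-1}$ of order $O(N_0)$. The entries of $G^{-1}$ are at most $\e^{O(D)}$. The Cauchy--Binet formula now gives the lemma.
\end{proof}

\begin{lemma}\label{lem:4}
Let all $z_l$ be non-zero, and let $Y(l)_\sigma$ be a multiple of $\widetilde T_\sigma$ by an element of absolute value $|z_l|^{\chi_\sigma}$. Then
\begin{multline*}
\frac{\log|\Delta|}{N_2}\le\sum_l\lambda_l\log\|\w_l\|_{Y(l)}+\sum_l\gamma_l\log|z_l|+\varepsilon\Lambda\bigl(1+\lambda_0\log(\kappa+1)\bigr)\\
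+\Bigl(1+\frac1\kappa\Bigr)\sum_{l<l'}\lambda_l\lambda_{l'}\log\max(|z_l|,|z_{l'}|)+o(1).
\end{multline*}
The real numbers $\gamma_l$ do not depend on $\Omega$, the $t_\sigma$ or the $z_l$. For $\Omega=\C$ the estimate is uniform when the $z_l$ vary in a compact subset of $\C^\ast$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:3} with $X(l)$ orthonormal for $Y(l)$, and note that $|\det Y(l)|=|z_l|^{\sum\chi_\sigma}$. Put $\mu(\ba)=D!/\ba!$. A unitary substitution acts unitarily on the monomials normalized by the factors $\mu^{1/2}$. So the entry of $\mathcal M'$ in row $(l,\ba,b)$ and column $(\bi,j)$ is at most
\[
|z_l|^{\,j-\chi\cdot\bi-b}\left(\binom jb\sqrt{\frac{\mu(\ba)}{\mu(\bi)}}\right)^{\varepsilon}.
\]
We bound each of the $N!=\e^{o(N_2)}$ terms of a minor.

Since $\mu$ is symmetric and $1\le\mu\le\kappa^D$, the sum of $\log\mu$ over all rows is $M\sum_\ba\log\mu(\ba)+O(DN_0)$. Its sum over the columns is $M\sum_\bi\log\mu(\bi)$. So the factors $\mu$ contribute at most $\e^{O(DN_0)}$.

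Next, $\binom jb\le(\kappa+1)^b\e^{D/(\kappa+1)}$ and $ND=(\kappa+1)\Lambda N_2$. By \eqref{eq:rows}, the binomial coefficients give the term containing $\varepsilon$. The factors $|z_l|^{-b}$ contribute $-\lambda_l^2$ to $\gamma_l$.

Finally, each interval $[i,i+1)$ with $0\le i<M$ contains exactly $N_0$ of the values $j-\chi\cdot\bi$. The sum of the numbers $(j-\chi\cdot\bi)\log|z_l|$ is largest when the larger values are matched with the larger $|z_l|$. It is then
\[
\frac{N_1^2}{N_0}\Bigl(\frac12\sum_l\lambda_l^2\log|z_l|+\sum_{l<l'}\lambda_l\lambda_{l'}\log\max(|z_l|,|z_{l'}|)\Bigr)+O(DN_0).
\]
As $N_1^2/N_0=(1+1/\kappa)N_2$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:5}
Let $\Omega$ be non-archimedean and $|z_l|\le1$ for all $l$. Let $\mathcal L$ be a set of indices such that $|z_l-z_\ast|\le\delta$ for $l\in\mathcal L$, where $|z_\ast|\le1$ and $0<\delta<1$. Let $Y_0,\dots,Y_{\kappa-1}$ be orthonormal for $\widetilde T$. Form a basis $Z$ from $Y$ by multiplying $Y_l$, for each $l\in\mathcal L$, by an element of absolute value $\delta^{\lambda_l}$. Then
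\begin{multline*}
\frac{\log|\Delta|}{N_2}\le\sum_{l\notin\mathcal L}\lambda_l\log\|\w_l\|_Y+\sum_{l\in\mathcal L}\lambda_l\log\bigl(\delta^{-\lambda_l}\|\w_l\|_Z\bigr)\\
+\log\delta\sum_{\substack{l<l'\\ l,l'\in\mathcal L}}\lambda_l\lambda_{l'}+o(1).
\end{multline*}
\end{lemma}

\begin{proof}
Put $A=\sum_{l\in\mathcal L}\lambda_l$ and $A_2=\sum_{l\in\mathcal L}\lambda_l^2$. Apply Lemma~\ref{lem:3} with $X(l)$ orthonormal for $Z$ if $l\in\mathcal L$, and for $Y$ otherwise. We have $|\det Z|=\delta^A$ and $|\det Y|=1$. The rows with $l\notin\mathcal L$ have entries of absolute value at most $1$.

For the other rows, expand the columns in the monomials $Z^\ba(z-z_\ast)^b$. The coefficient of such a monomial is at most $\delta^{-\omega(\ba)}$, where $\omega(\ba)=\sum_{l\in\mathcal L}\lambda_la_l$ and $a_l$ is the exponent of $Z_l$. The row $(l,\ba',b')$ takes on this monomial a value of size at most $\delta^{b-b'}$.

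By the Laplace and Cauchy--Binet expansions, every minor of $\mathcal M'$ is at most the largest of the numbers
\[
\delta^{\sum(b-\omega(\ba))-\sum b'}.
\]
Here the first sum runs over a set of distinct pairs $(\ba,b)$, and the second over the rows with $l\in\mathcal L$. Keeping only the negative terms and using \eqref{eq:mom}, we see that the first sum is at least
\[
-\frac12\sum_\ba\omega(\ba)^2+O(DN_0)=-\frac12(A^2+A_2)N_2+O(DN_0).
\]
The second sum is $A_2N_2+O(DN_0)$. Together with the factors $|\det Z|^{\lambda_lN_2}$, this gives the exponent $(A^2-3A_2)N_2/2$ for $\delta$. That is the assertion, because $(A^2-A_2)/2=\sum_{l<l'}\lambda_l\lambda_{l'}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:1}]
\emph{Removing the diagonals.} Fix $l<l'$. Give $K(z_0,\dots,z_{L-1})$ the $(z_l-z_{l'})$-adic absolute value, which is trivial on $K$. Since $\w_l$ and $\w_{l'}$ are independent, there is a basis $Y$ over $K$ in which only $Y_l$ is non-zero at $\w_l$ and only $Y_{l'}$ is non-zero at $\w_{l'}$. Apply Lemma~\ref{lem:5} with $\mathcal L=\{l,l'\}$, $\widetilde T=T$, $z_\ast=z_l$ and $\delta=|z_l-z_{l'}|$. Its first two sums vanish. So there are integers $e_{ll'}=\lambda_l\lambda_{l'}N_2+o(N_2)$ such that
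\[
\Theta=\Delta\Big/\prod_{l<l'}(z_l-z_{l'})^{e_{ll'}}
\]
is a polynomial. Put $\Theta_0=\Theta(1,y,\dots,y^{L-1})\in K^\ast$. We bound $\Theta_0$ at every place.

\emph{The place $\p$.} Put $\delta=\rho^e$ and $U=U_\p$. Use the Gauss norm of the polydisc $|z_l-1|\le\delta$. This polydisc contains the point $(y^l)_l$, so $|\Theta_0|_\p\le|\Theta|$. Also $|z_l-z_{l'}|=\delta$.

Take $|t_{\nu,\tau}|=(\rho U)^{\tau-\bar\tau}$. Expanding $u^l$ at $u=u_1$ and differentiating, we get
\[
\w_l=\sum_{i\le l}\binom liu_1^{l-i}\,\mathbf v_i,\qquad\mathbf v_i=\Bigl(\tbinom i\tau(u_\nu-u_1)^{i-\tau}\Bigr)_{(\nu,\tau)},
\]
where the entries with $\tau>i$ are zero. By \eqref{eq:h1} and $|y|_\p=1$, we have $|u_1|_\p\le U$ and $\|\mathbf v_i\|_{\widetilde T}\le(\rho U)^{i-\bar\tau}$.

Choose $Y$ orthonormal for $\widetilde T$ with $Y_j(\mathbf v_i)=0$ for $j>i$. Then $Y_j(\w_l)=0$ for $j>l$, and $|Y_j(\w_l)|\le U^{l-\bar\tau}\rho^{j-\bar\tau}$ for $j\le l$. Since $\delta^{\lambda_j}=\rho^{L-j}$, it follows that
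\[
\delta^{-\lambda_l}\|\w_l\|_Z\le(\rho U)^{l-\bar\tau}.
\]
Apply Lemma~\ref{lem:5} with $z_\ast=1$ and all indices in $\mathcal L$. By \eqref{eq:mean},
\begin{equation}\label{eq:atp}
\frac{\log|\Theta_0|_\p}{N_2}\le\frac{\Lambda(J+1)}6\log(\rho U_\p)+o(1).
\end{equation}

\emph{The other places.} Let $v\ne\p$, and put $\varepsilon_v=1$ or $0$ according as $v$ is infinite or finite. Let $\bar\chi$ be the mean of the $\chi_\nu$, and take
\[
|t_{\nu,\tau}|=U_v^{\tau-\bar\tau}\,|y|_v^{\bar\tau\bar\chi-\tau\chi_\nu}.
\]
The product of these numbers is $1$.

If $v$ is finite, use the Gauss norm of the polydisc $|z_l|\le|y|_v^l$. Then $|\Theta_0|_v\le|\Theta|$ and $|z_l-z_{l'}|=\max(|y|_v^l,|y|_v^{l'})$.

If $v$ is infinite, put $z_l=y^l(1+\zeta_l/2)$ and average over the $\zeta_l$ on the unit circle. By subharmonicity, $\log|\Theta_0|_v$ is at most the mean of $\log|\Theta|$. The mean of $\log|z_l|$ is $l\log|y|_v$. The mean of $\log|z_l-z_{l'}|$ is at least $\log\bigl(\frac12\max(|y|_v^l,|y|_v^{l'})\bigr)$. Moreover $|z_l|\le\frac32|y|_v^l$.

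In both cases \eqref{eq:h1} gives
\[
\|\w_l\|_{Y(l)}\le U_v^{\,l-\bar\tau}\,|y|_v^{\bar\tau\bar\chi}\bigl(2^l\sqrt{3\kappa/2}\bigr)^{\varepsilon_v}.
\]
For $l<l'$ we have $\log\max(|y|_v^l,|y|_v^{l'})=l\log|y|_v+(l'-l)\log^+|y|_v$. Lemma~\ref{lem:4} and \eqref{eq:mean} therefore give
\begin{multline}\label{eq:atv}
\frac{\log|\Theta_0|_v}{N_2}\le\frac{\Lambda(J+1)}6\log U_v+\gamma\log|y|_v\\
+\frac{\log^+|y|_v}\kappa\sum_{l<l'}\lambda_l\lambda_{l'}(l'-l)+\varepsilon_v\Lambda E+o(1).
\end{multline}
Here $\gamma$ does not depend on $v$, and
\[
E=\frac12\log\frac{3\kappa}2+\frac{L-1}3\log2+1+\lambda_0\log(\kappa+1)+\Lambda .
\]
The last summand accounts for the factors $\frac32$ and $\frac12$, since
\[
\Bigl(\Bigl(1+\frac1\kappa\Bigr)\log\frac32+\log2\Bigr)\sum_{l<l'}\lambda_l\lambda_{l'}\le\Lambda^2.
\]
By \eqref{eq:par}, $E<3J+2$.

\emph{Conclusion.} Outside a finite set of places, independent of $D$, we have $U_v=|y|_v=1$ and the entries of $\mathcal M$ have $v$-integral coefficients. At such places $|\Theta_0|_v\le1$ by Gauss's lemma.

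Sum \eqref{eq:atp} and \eqref{eq:atv} over the finite set with the weights $n_v$. Apply the product formula to $\Theta_0$ and to $y$, and let $D\to\infty$. Using \eqref{eq:h2} and $\sum_{l<l'}\lambda_l\lambda_{l'}(l'-l)\le J\Lambda^2$, and dividing by $\Lambda$, we get
\[
0\le-5(J+1)+\frac{J\Lambda h}\kappa+E<-5(J+1)+\frac J2+3J+2 .
\]
The right side is negative. This contradiction proves the proposition.
\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Put $y=\beta\xi$ and $h=h(y)$. We may assume that $\ord_\p(1-y)>0$, so that $\ord_\p y=0$. Write $y=\zeta\prod_{i=0}^m\xi_i^{b_i}$, where $\zeta$ is a root of unity, $\xi_0=\beta$ and $b_0=1$. Put $H_0=H$ and $H_i=\max(1,h(\xi_i))$ for $i\ge1$. Let
\[
B=2(m+1),\qquad C=24(m+1)d\,2^m|D_K|^{1/2}\e^{d(B+30)}.
\]
If $h<2C\theta H$, then Liouville's inequality gives
\[
\ord_\p(1-y)\le d(h+\log2)/\log2\le4dC\theta H,
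\]
which implies \eqref{eq:main}. So assume that $h\ge2C\theta H$.

There are more than $h/(4H)$ multiples $\chi$ of $1/\lfloor h\rfloor$ in $[0,1/(2H)]$. For each of them put $g_\chi=\prod_i\xi_i^{-\lfloor\chi b_i\rfloor}$. Then
\begin{equation}\label{eq:frac}
\log|g_\chi|_v+\chi\log|y|_v=\sum_{i=0}^m\{\chi b_i\}\log|\xi_i|_v .
\end{equation}
For $i\ge1$, cut $[0,1)$ into at most $2H_i$ intervals of length at most $1/H_i$. The numbers $\{\chi b_0\}=\chi$ already lie in one interval of length $1/H_0$. At the cost of a factor $2^m\theta$, we keep only values of $\chi$ for which each $\{\chi b_i\}$ lies in one fixed interval. Let $f_i$ be a point of that interval. Then \eqref{eq:frac} is at most
\[
\log V_v:=\sum_if_i\log|\xi_i|_v+\sum_i\bigl|\log|\xi_i|_v\bigr|/H_i ,
\]
and $\sum_vn_v\log V_v\le B$.

We have $|\ord_\p\xi_i|\le dH_i/\log2$. So by \eqref{eq:frac}, $\ord_\p g_\chi$ takes at most $3(m+1)d$ values. We keep only the $\chi$ giving the most frequent value $o$. They form a set $\mathcal A$ with
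\[
|\mathcal A|\ge\frac h{12(m+1)d\,2^m\theta H}.
\]

Let $j$ be the least positive integer with $N(\p)^j\ge2|D_K|^{1/2}\e^{d(B+30)}$, and put $X=N(\p)^{j/d}\e^{-B-30}$. By Blichfeldt's principle, at least $X^d|D_K|^{-1/2}\ge2$ integers $x$ of $K$ satisfy $|x|_v\le X$ at all infinite places. At least half of them are non-zero. They are distinct modulo $\p^j$, because $(2X)^d<N(\p)^j$.

For these $x\ne0$ and for $\chi\in\mathcal A$, the products $xg_\chi$ fall into the $N(\p)^j$ classes of $\p^o/\p^{o+j}$, taken locally at $\p$. Some class contains the products of at least
\[
\frac{|\mathcal A|\,X^d}{2|D_K|^{1/2}N(\p)^j}\ge\frac h{C\theta H}
\]
pairs $(x,\chi)$, and these pairs have distinct $\chi$. Choose $k=\lceil h/(C\theta H)\rceil\ge2$ of them. Let $\chi_1<\dots<\chi_k$ be their second components and $u_1,\dots,u_k$ the corresponding products.

Put $U_v=XV_v$ for infinite $v$, $U_v=V_v$ for finite $v\neq\p$, and $U_\p=|g_{\chi_1}|_\p\le V_\p$. Define $\rho$ by $n_\p\log\rho=-(j/d)\log N(\p)$. Then \eqref{eq:h1} and \eqref{eq:h2} hold.

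Let $e=\lfloor\ord_\p(1-y)/j\rfloor$. Either $e=0$, or Proposition~\ref{prop:1} applies and gives $e<18C\theta H\log k$. Since $k\le h/(\theta H)$,
\[
\ord_\p(1-y)<j(e+1)\le19jC\,\theta H\log^\ast\Bigl(\frac h{\theta H}\Bigr).
\]
Finally, $j\le3d(m+17)\log^\ast|D_K|$, and hence $19jC\le c_2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:2}]
For (i), apply Theorem~\ref{thm:1} with $K=\mathbb Q$, $m=1$, $\xi_1=b/a$ and $\beta=H=1$. Part (ii) follows from (i) and $a^n-b^n\ge a^{n-1}$.

For (iii) we may assume that $n$ is large and that $P=P(a^n-b^n)\le n^2$. The primitive prime divisors of $a^n-b^n$ are congruent to $1$ modulo $n$. Counted with multiplicity, their logarithms have sum at least $\frac12\varphi(n)\log a$; see \cite[Lemma 2.2]{J}. By (i),
\[
\sum_{p\le P,\ p\equiv1\ (n)}\log p\gg\frac{\varphi(n)}{\log n}.
\]
The left side is at most $2(P/n)\log n$, so $P\ge n^{3/2}$. The Brun--Titchmarsh inequality then bounds the left side by $6P/\varphi(n)$, and (iii) follows.
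\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Put $\mathcal H=h(\alpha x)$ and $Y=\beta y$. We may assume that $s\ge2$ and $\mathcal H\ge2H$. Then $h(Y)>0$. Since $x$ is an $S$-unit,
\[
\sum_{v\in S}n_v\log^+\frac1{|1-Y|_v}\ge\mathcal H-H .
\]
So some $v\in S$ satisfies $-n_v\log|1-Y|_v\ge\mathcal H/(2s)$. Let $h_K$ be the class number. At this place $|1-Y^{h_K}|_v\le c_5|1-Y|_v$.

Fix fundamental units $\varepsilon_1,\dots,\varepsilon_r$ of $K$. Choose generators $\pi_i$ of $\p_i^{h_K}$ with $h(\pi_i)\le c_6\log N(\p_i)$; see \cite[Lemma 3]{GY}. Then $y^{h_K}$ is a unit times $\prod\pi_i^{b_i}$, where $b_i=\ord_{\p_i}y$. By \cite[Lemma 3]{BG}, $\prod_i\log N(\p_i)\le c_7R_S$. So the value of $\theta$ for the generators $\varepsilon_j,\pi_i$ is at most $c_8^sR_S$.

If $v$ is infinite, Theorem~\ref{thm:A} applied to $Y^{h_K}$ gives
\begin{equation}\label{eq:su}
\mathcal H\le c_9^sR_SH\log^\ast(\mathcal H/H).
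\end{equation}

Now let $v$ be finite, say $v=\p_t$. Then $\ord_{\p_t}Y=0$, so $|b_t|\le dH/\log N(\p_t)$ and $h(\beta^{h_K}\pi_t^{b_t})\le c_{10}H$. Apply Theorem~\ref{thm:1} with the coefficient $\beta^{h_K}\pi_t^{b_t}$ and with the generators other than $\pi_t$. For these, $\theta\le c_{11}^sR_S/\log N(\p_t)$. Multiplying \eqref{eq:main} by $\log N(\p_t)$, we obtain \eqref{eq:su} again.

It follows from \eqref{eq:su} that $\mathcal H\le c_{12}^sR_S(\log^\ast R_S)H$. Since $\max(h(x),h(y))\le\mathcal H+H+\log2$, the theorem is proved.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:4}]
We follow the splitting argument of Pasten \cite{P2}. By Theorem~\ref{thm:3} we may assume that $R$ is large, and by symmetry that $a\ge c/2$. Put $E=\exp\sqrt{\log R\log\log R}$. By \cite[Theorem 16.8]{P1},
\[
\prod_{p\mid abc}\ord_p(abc)\ll R^3.
\]
So the number $m$ of primes occurring in $bc$ with exponent greater than $E$ satisfies $m\ll\sqrt{\log R/\log\log R}$.

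Write $b/c=\beta\xi$, where $\xi$ is the part composed of these primes. Then $h(\beta)\le E\log R$ and $\theta\le(\log R)^m\le E^{O(1)}$. Theorem~\ref{thm:1} gives $\ord_pa\le E^{O(1)}\log^\ast\log c$ for every prime $p\mid a$. Hence
\[
\log(c/2)\le\log a\le E^{O(1)}\log R\,\log^\ast\log c,
\]
and the corollary follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{B} E. Bombieri, Effective Diophantine approximation on $\mathbb G_m$, \emph{Ann. Scuola Norm. Sup. Pisa} \textbf{20} (1993), 61--89.
\bibitem{BG} Y. Bugeaud and K. Gy\H ory, Bounds for the solutions of unit equations, \emph{Acta Arith.} \textbf{74} (1996), 67--80.
\bibitem{BL} Y. Bugeaud and M. Laurent, Minoration effective de la distance $p$-adique entre puissances de nombres alg\'ebriques, \emph{J. Number Theory} \textbf{61} (1996), 311--342.
\bibitem{EG} J.-H. Evertse and K. Gy\H ory, \emph{Unit Equations in Diophantine Number Theory}, Cambridge University Press, 2015.
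\bibitem{FW} G. Faltings and G. W\"ustholz, Diophantine approximations on projective spaces, \emph{Invent. Math.} \textbf{116} (1994), 109--138.
\bibitem{G} K. Gy\H ory, Bounds for the solutions of $S$-unit equations and decomposable form equations II, \emph{Publ. Math. Debrecen} \textbf{94} (2019), 507--526.
\bibitem{GY} K. Gy\H ory and K. Yu, Bounds for the solutions of $S$-unit equations and decomposable form equations, \emph{Acta Arith.} \textbf{123} (2006), 9--41.
\bibitem{J} M. Jaswal, The largest prime factor of $a^n-b^n$ exceeds $n^{3/2-\varepsilon}$ for almost all $n$, arXiv:2612.21348.
\bibitem{La} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry II}, Springer, 2004.
\bibitem{LF} S. Le Fourn, Tubular approaches to Baker's method for curves and varieties, \emph{Algebra Number Theory} \textbf{14} (2020), 763--785.
\bibitem{Ma} M. Maculan, Geometric invariant theory and Roth's theorem, arXiv:1305.0926.
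\bibitem{Mo} A. Moriwaki, Inequality of Bogomolov--Gieseker type on arithmetic surfaces, \emph{Duke Math. J.} \textbf{74} (1994), 713--761.
\bibitem{MW} M. R. Murty and S. Wong, The $ABC$ conjecture and prime divisors of the Lucas and Lehmer sequences, in: \emph{Number Theory for the Millennium III}, A K Peters, 2002, 43--54.
\bibitem{P1} H. Pasten, Shimura curves and the $abc$ conjecture, \emph{J. Number Theory} \textbf{254} (2024), 214--335.
\bibitem{P2} H. Pasten, The largest prime factor of $n^2+1$ and improvements on subexponential $ABC$, \emph{Invent. Math.} \textbf{236} (2024), 373--385.
\bibitem{P3} H. Pasten, A bound related to the $abc$ conjecture, arXiv:2612.02284.
\bibitem{St} C. L. Stewart, On divisors of Lucas and Lehmer numbers, \emph{Acta Math.} \textbf{211} (2013), 291--314.
\bibitem{Y} K. Yu, $p$-adic logarithmic forms and group varieties III, \emph{Forum Math.} \textbf{19} (2007), 187--280.
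\bibitem{Z} R. Zhang, A subexponential upper bound for $\log c$ in the $abc$ conjecture, preprint, 2026; cited from \cite{P3}.
\bibitem{X1} \emph{On the number of solutions of cubic and quartic Thue equations $F(x,y)=1$}, arXiv:2612.41015.
\bibitem{X2} \emph{Ten existential witnesses for the integers in the rationals}, arXiv:2612.50279.
\end{thebibliography}

\end{document}
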